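\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Analytic quasi-periodic Schr\"odinger operators\\ with Cantorval spectrum.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every Diophantine frequency we construct analytic one-frequency
Schr\"odinger operators on $\Z$ whose spectrum is a Cantorval: it has
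uncountably many components and is the closure of its interior. The
potentials with this property are dense among the subcritical ones.
As a consequence, the conjectured generic density of Type~I energies fails
in the inductive limit topology of real analytic potentials.
\end{abstract}

\section{Introduction}

The subject of this paper is the shape of the spectrum $\Sigma_v$ of
\[
(H_vs)_k=s_{k+1}+s_{k-1}+v(x+k\alpha)s_k,\qquad s\in\ell^2(\Z).
\]
The potential $v$ is real analytic and $2\pi$-periodic. The frequency
$\alpha$ is fixed throughout and is Diophantine, which means that for some
$c,\tau>0$
\begin{equation}\label{eq:dio}
|e^{ij\alpha}-1|\ge c|j|^{-\tau}\qquad\text{for all integers } j\neq0 .
\end{equation}
We will show that $\Sigma_v$ can be a \emph{Cantorval} \cite{MO}. Such a set
is the closure of its interior, its boundary is a Cantor set, and none of its
components is isolated.

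Usually $\Sigma_v$ is a Cantor set. For $v=2\lambda\cos x$ this is the Ten
Martini theorem \cite{AJ}. It also holds where the Lyapunov exponent is
positive \cite{GS,GJY2,HSY}, for operators of Type~I \cite{GJY1}, and for
generic analytic potentials \cite{LYZ}. Argentieri and Avila \cite{AA} have
recently announced that it does not always hold: there are small analytic
potentials whose spectrum contains intervals. This leaves the question whether
the Cantor structure survives at least locally. If $v$ is not constant, must
some portion of $\Sigma_v$ be nowhere dense? Our answer is no, for a dense set
of potentials in the whole subcritical regime.

Cantorvals have been conjectured to occur as spectra of two dimensional
quasicrystal models \cite{DEG,BGM}. We do not treat these models, and we know
of no earlier Cantorval spectrum among the operators $H_v$. Spectra can be
prescribed to a large extent for almost periodic Jacobi matrices \cite{SY},
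and for certain non-analytic potentials with point spectrum \cite{P}, but
neither method applies to $H_v$. The difficulty is visible near $v=0$. To first
order, one Fourier mode of $v$ governs two gaps, which lie at opposite
energies. If the intervals are to be dense, both gaps of infinitely many such
pairs have to be closed, and the two linearized conditions coincide. We avoid
this by placing every new interval very close to the edge of an open gap, and
by controlling it with modes $e^{ijx}$ for which $j\alpha$ is close to
$2\pi\Z$. On the intervals that already exist these modes act almost like a
constant, and a constant opens no gaps.

In section~\ref{sec:families} we recall the facts that we take from the
literature and introduce analytic families of Bloch waves. Each exact family
produces intervals in the spectrum.

In section~\ref{sec:newton} an approximate family is corrected to an exact one
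by a change of the potential. This is a Newton scheme with counterterms and an
approximate inverse, in the tradition of \cite{M,Z}. We know \cite{AA} only from
the reports in \cite{GJY2,LYZ}. For a single interval our scheme may overlap
with that work, and we claim no novelty for the existence of intervals.

Section~\ref{sec:edges} deals with gap edges. In~\ref{sub:add} a new interval
is created near a given edge while all the old ones are kept. This is the main
step. In~\ref{sub:open} a gap is opened under the same constraint, with the
help of an argument of Moser and P\"oschel \cite{MP}.

In section~\ref{sec:cantorval} the two steps are iterated, which gives our main
result, theorem~\ref{thm:main}. In~\ref{sub:cons} we apply it to small
potentials, to arbitrary analytic potentials, and to a conjecture of Ge,
Jitomirskaya and You.

\section{Families of Bloch waves}\label{sec:families}

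\subsection{Transfer matrices}

For a function $f$ of period $4\pi$ we write
\[
f=\sum_{j\in\frac12\Z}[f]_j\,e^{ijx},\qquad [f]=[f]_0,\qquad
\|f\|_h=\sum_j|[f]_j|\,e^{h|j|},\qquad f_\pm(x)=f(x\pm\alpha).
\]
The norm is submultiplicative. Let $\cP_h$ be the space of real
$2\pi$-periodic functions with $\|v\|_h<\infty$. If $g$ is $2\pi$-periodic and
$[g]=0$, then by (\ref{eq:dio}) the equation $a-a_-=g$ has a $2\pi$-periodic
solution with $[a]=0$ and
\begin{equation}\label{eq:coh}
\|a\|_{h-\delta}\le C\delta^{-\tau}\|g\|_h .
\end{equation}
The letter $C$ denotes constants that depend only on $\alpha$.

The set $\Sigma_v$ does not depend on $x$, and the Hausdorff distance between
$\Sigma_v$ and $\Sigma_{\tilde v}$ is at most $\sup|v-\tilde v|$. By an
\emph{edge} of a compact subset of $\R$ we mean an endpoint of a complementary
interval, bounded or not. Put
\[
A(x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix},\qquad
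A_k(x)=A(x+(k-1)\alpha)\cdots A(x),
\]
\[
L(v,E,y)=\lim_{k\to\infty}\frac1{2\pi k}\int_0^{2\pi}\log\|A_k(x+iy)\|\,dx\ \ge0 .
\]
An energy $E\in\Sigma_v$ is \emph{supercritical} if $L(v,E,0)>0$,
\emph{subcritical} if $L(v,E,y)=0$ for all small $y$, and \emph{critical}
otherwise. We use the following known facts.

\begin{itemize}
\item[(A)] $L$ is jointly continuous in $v\in\cP_h$, $E\in\R$ and $|y|<h$
\cite{BJ,JKS}. As a function of $y$ it is even, convex and piecewise affine
with integer slopes. If it is constant and positive near $y=0$, then
$E\notin\Sigma_v$ \cite{A1}.
\item[(B)] If $\|A_k(x)\|$ grows exponentially, uniformly in $x\in\R$, then
$E\notin\Sigma_v$. If $H_vs=Es$ has a bounded solution $s\ne0$, then
$E\in\Sigma_v$ \cite{J}.
\item[(C)] If $E$ is a subcritical edge of $\Sigma_v$, then there are a sign
$\eps$, a real number $\kappa\ne0$ and an analytic map $B:\R\to SL(2,\R)$ with
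$B(x+2\pi)=\pm B(x)$, such that
\begin{equation}\label{eq:red}
A(x)B(x)=\eps B(x+\alpha)\begin{pmatrix}1&\kappa\\0&1\end{pmatrix}.
\end{equation}
\end{itemize}

Fact (C) combines gap labelling, almost reducibility \cite{A2} and Eliasson's
theorem \cite{E}. In this form it is contained in
\cite[Theorem~3.1 and Proposition~3.2]{LYZ}, where $\kappa\neq0$ is stated for
bounded gaps. At the two outer edges $\kappa\ne0$ holds for the following
reason. If $\kappa=0$, then $s_ks_{k-1}$ is quasi-periodic for every real
solution $s$, and either sign can be prescribed at $k=0$. The restriction $f$
of $s$ to $\{0,\dots,k-1\}$ satisfies
$\langle f,(H_v-E)f\rangle=-s_0s_{-1}-s_ks_{k-1}$. So $H_v-E$ would be
indefinite.

\begin{definition}
Let $U\subset\R$ be open. Then $\cS_h(U)$ is the set of all $v\in\cP_h$ such
that $\Sigma_v$ meets $U$ but not $\partial U$, and $L(v,E,y)=0$ for all
$E\in\Sigma_v\cap U$ and $|y|<h$.
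\end{definition}

The main case is $U=\R$. The zero potential lies in every $\cS_h(\R)$. For
$0<\lambda<1$ the potential $2\lambda\cos x$ lies in $\cS_h(\R)$ with
$h=-\log\lambda$ \cite{A1}.

\begin{lemma}\label{lem:open}
Let $0<h'<h$ and $v\in\cP_h$.

a) If $L(v,E,y)=0$ for $|y|<h$, then $L(\tilde v,\tilde E,y)=0$ for
$|y|\le h'$, whenever $(\tilde v,\tilde E)$ is close enough to $(v,E)$ in
$\cP_h\times\R$ and $\tilde E\in\Sigma_{\tilde v}$.

b) If $v\in\cS_h(U)$, then a neighborhood of $v$ in $\cP_h$ lies in
$\cS_{h'}(U)$.
\end{lemma}

\begin{proof}
a) Fix $y_0\in(h',h)$. By continuity $L(\tilde v,\tilde E,y_0)<y_0-h'$. A
nonzero slope somewhere in $[0,h')$ would be at least $1$, and convexity would
give the opposite inequality. Hence $L(\tilde v,\tilde E,\cdot)$ is constant on
$[-h',h']$, and by (A) the constant is $0$.

b) The set $\Sigma_v\cap U$ is compact and $\Sigma_v$ has positive distance
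from $\partial U$. So $\Sigma_{\tilde v}$ misses $\partial U$, the set
$\Sigma_{\tilde v}\cap U$ is close to $\Sigma_v\cap U$, and a) applies.
\end{proof}

\subsection{Families and their determinants}

Let $I\subset(0,\pi/2)$ be a finite, possibly empty, union of disjoint compact
intervals, and put $\Omega_r=\{z\in\C:\dist(z,I)<r\}$. The radius $r\le1$ is
always so small that the neighborhoods of the single intervals are disjoint
and lie in $0<\re z<\pi/2$. For functions $f(x,z)$ that are holomorphic in
$z\in\Omega_r$ define
\[
\|f\|_{h,r}=\sum_je^{h|j|}\sup_{\Omega_r}|[f]_j|,\qquad
f^*(x,z)=\overline{f(\bar x,\bar z)} .
\]
This norm is submultiplicative and invariant under $*$, and (\ref{eq:coh})
holds for it as well.

\begin{definition}
A \emph{family} over $(I,h,r)$ is a triple $F=(v,\psi,E)$ together with a sign
$\eps$ on each component of $\Omega_r$. Here $v\in\cP_h$, the function $E=E^*$
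is bounded and holomorphic on $\Omega_r$, and $\|\psi\|_{h,r}<\infty$. On each
component $\psi$ is either periodic or antiperiodic under $x\mapsto x+2\pi$;
we call this its parity. Put
\begin{align*}
Df&=\eps(e^{iz}f_++e^{-iz}f_-)+(v-E)f, & R&=D\psi,\\
W&=\eps(e^{iz}\psi\psi^*_--e^{-iz}\psi^*\psi_-), & N&=[\psi\psi^*].
\end{align*}
We call $R$ the \emph{defect}. The family is \emph{exact} if $R=0$.
\end{definition}

Note that $v$ does not depend on $z$. The distance between two families with
the same signs and parities is
$\|v-\tilde v\|_h+\|\psi-\tilde\psi\|_{h,r}+\sup|E-\tilde E|$.

A family defines discrete curves
\[
\gamma_k=\eps^k\bigl(e^{ikz}\psi(x+k\alpha,z),\,
e^{-ikz}\psi^*(x+k\alpha,z)\bigr)\in\C^2,
\]
which we describe by determinants of neighboring points, as in \cite{HK}. One
has $\det(\gamma_k,\gamma_{k-1})=W(x+k\alpha)$. For an exact family both
coordinates of $\gamma$ solve $H_vs=Es$. In general, inserting the definitions
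gives
\begin{equation}\label{eq:W}
W_+-W=\psi^*R-\psi R^* .
\end{equation}
In particular $[\psi^*R]$ is invariant under $*$.

For $j\in\Z$ define the \emph{resonant point} $z_j\in(-\pi/2,\pi/2]$ by
\[
2z_j+j\alpha\in2\pi\Z,\qquad\text{and put}\qquad S_r=\{j:z_j\in\Omega_r\}.
\]
These points are distinct and dense, and $z_{j-l}\equiv z_j-z_l$ modulo $\pi$.

\begin{lemma}\label{lem:exact}
Let $F$ be exact and let $[W]$ have no zeros. Then $E$ is strictly monotone on
each interval of $I$, one has $E(I)\subset\Sigma_v$, and
\begin{equation}\label{eq:vanish}
[\psi^2]_j(z_j)=0\qquad\text{for all } j\in S_r .
\end{equation}
\end{lemma}

\begin{proof}
The inclusion follows from (B). Differentiate $D\psi=0$ with respect to $z$:
\begin{equation}\label{eq:diff}
D\psi'+i\eps(e^{iz}\psi_+-e^{-iz}\psi_-)=E'\psi .
\end{equation}
Multiply by $\psi^*$ and take the mean. As $[\psi^*Df]=[fR^*]=0$, we get
$NE'=i[W]$. Thus $E'$ has no zeros.

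At $z=z_j$ we have $e^{-iz}[fg_-]_j=e^{iz}[f_+g]_j$ for all $f,g$. Hence
$[\psi D\psi']_j=[\psi'D\psi]_j=0$ and
$[\psi(e^{iz}\psi_+-e^{-iz}\psi_-)]_j=0$ at this point. Multiplying
(\ref{eq:diff}) by $\psi$ now gives (\ref{eq:vanish}).
\end{proof}

Variations of $\psi$ will be written in the frame $\psi,\psi^*$.

\begin{lemma}\label{lem:var}
If $a-a_-=\psi^*g$ and $b-e^{-2iz}b_-=\psi g$, then
\[
D(a\psi-b\psi^*)=gW+aR-bR^* .
\]
\end{lemma}

\begin{proof}
Subtract the second of the following equations from the first:
\begin{align*}
D(a\psi)-aR&=\eps\bigl(e^{iz}(a_+-a)\psi_+-e^{-iz}(a-a_-)\psi_-\bigr)\\
&=\eps\bigl(e^{iz}(g\psi\psi^*)_+-e^{-iz}g\psi^*\psi_-\bigr),\\
D(b\psi^*)-bR^*&=\eps\bigl((e^{iz}b_+-e^{-iz}b)\psi^*_+
-(e^{iz}b-e^{-iz}b_-)\psi^*_-\bigr)\\
&=\eps\bigl(e^{iz}(g\psi\psi^*)_+-e^{iz}g\psi\psi^*_-\bigr).\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem:div}
Let $G$ be $2\pi$-periodic in $x$ with $[G]_j(z_j)=0$ for all $j\in S_r$. Then
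$b-e^{-2iz}b_-=G$ has a $2\pi$-periodic solution with
$\|b\|_{h,r-\delta}\le C\delta^{-1}\|G\|_{h,r}$ for $0<\delta<r$.
\end{lemma}

\begin{proof}
Put $[b]_j=[G]_j/(1-e^{-2i(z-z_j)})$. For $|\im z|\le1$ the denominator is at
least $C^{-1}\dist(z,z_j+\pi\Z)$ in modulus. Let $z\in\Omega_{r-\delta}$. If
this distance is at least $\delta/2$, then
$|[b]_j(z)|\le C\delta^{-1}\sup_{\Omega_r}|[G]_j|$. Otherwise the nearest point
of $z_j+\pi\Z$ lies in $\Omega_r$, so it is $z_j$ and $j\in S_r$. Cauchy's
estimate then gives
$|[G]_j(z)|\le2\delta^{-1}|z-z_j|\sup_{\Omega_r}|[G]_j|$, and the same bound
follows.
\end{proof}

\section{From approximate to exact families}\label{sec:newton}

\subsection{Regular families}

The conditions of lemma~\ref{lem:div} will be met by adding a function $w$ to
the potential. Define
\[
e_w=\frac{[w\psi\psi^*]}{N},\qquad
(Kw)_j=[(w-e_w)\psi^2]_j(z_j)\quad(j\in S_r).
\]
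For complex sequences $\xi=(\xi_j)$ let
$|\xi|_\sigma=\sum|\xi_j|e^{\sigma|j|}$. The map $K$ is real linear, and
\begin{equation}\label{eq:Kbound}
|Kw|_\sigma\le\|(w-e_w)\psi^2\|_{\sigma,r}.
\end{equation}

\begin{definition}
Let $M\ge2$. A family over $(I,h,r)$ is \emph{$M$-regular} if
\begin{itemize}
\item[(i)] $\|\psi\|_{h,r}\le M$, and $|N|,|[W]|\ge1/M$ on $\Omega_r$;
\item[(ii)] for every $\sigma\in(0,h]$ and every sequence $\xi$ on $S_r$ with
$|\xi|_\sigma<\infty$ there is $w\in\cP_\sigma$ with $Kw=\xi$ and
$\|w\|_\sigma\le M|\xi|_\sigma$.
\end{itemize}
It is \emph{regular} if this holds for some $M$.
\end{definition}

A family stays $M$-regular when $I$, $h$ or $r$ is made smaller, because $\xi$
can be extended by zero.

\begin{remark}\label{rem:half}
Suppose that for each $\xi$ there is $w$ with $\|w\|_\sigma\le M|\xi|_\sigma$
and only $|Kw-\xi|_\sigma\le\frac12|\xi|_\sigma$. Applying this to the
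successive errors and summing, we obtain (ii) with the constant $2M$.
\end{remark}

\begin{lemma}\label{lem:stable}
There is a constant $C_1$ with the following property. If $F$ is $M$-regular
and $\tilde F$ has distance at most $M^{-C_1}$ from $F$, then $\tilde F$ is
$2M$-regular.
\end{lemma}

\begin{proof}
Let $d\le M^{-C_1}$ be the distance. The functions $N$ and $[W]$ change by at
most $CMd$, which gives (i). As in (\ref{eq:Kbound}) we get
$|\tilde Kw-Kw|_\sigma\le M^Cd\,\|w\|_\sigma$ for all $\sigma\le h$. So (ii)
follows from remark~\ref{rem:half}.
\end{proof}

\subsection{The iteration}

\begin{lemma}\label{lem:step}
Let $F$ be $M$-regular over $(I,h,r)$ and let $0<\delta<\min(h,r)$. Suppose that
$w\in\cP_h$ satisfies
\begin{equation}\label{eq:solv}
(Kw)_j=-\Bigl[\psi R-\frac{[\psi^*R]}{N}\psi^2\Bigr]_j(z_j)
\qquad\text{for all } j\in S_r ,
\end{equation}
and put $\mu=\|R\|_{h,r}+\|w\|_h$. Then there is a family over
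$(I,h-\delta,r-\delta)$ with potential $v+w$, whose distance from $F$ is at most
$(M/\delta)^C\mu$ and whose defect has norm at most $(M/\delta)^C\mu^2$.
\end{lemma}

\begin{proof}
Set
\[
e=e_w+\frac{[\psi^*R]}N,\qquad g=-\frac{R+(w-e)\psi}{[W]} .
\]
Then $e=e^*$ by (\ref{eq:W}), and $[\psi^*g]=0$. Condition (\ref{eq:solv}) says
that $[\psi g]_j(z_j)=0$ for $j\in S_r$. The products $\psi^*g$ and $\psi g$ are
$2\pi$-periodic. So (\ref{eq:coh}) and lemma~\ref{lem:div} provide functions
$a,b$ as in lemma~\ref{lem:var}. The function $\varphi=a\psi-b\psi^*$ has the
parity of $\psi$. On the smaller domain the norms of $e,g,a,b,\varphi$ are at
most $(M/\delta)^C\mu$. By (\ref{eq:W}) and (\ref{eq:coh}) the same holds for
$W-[W]$. According to lemma~\ref{lem:var}, the defect of
$(v+w,\psi+\varphi,E+e)$ is
\[
R+(w-e)\psi+D\varphi+(w-e)\varphi=g(W-[W])+aR-bR^*+(w-e)\varphi .
\]
Each term on the right is a product of two of the small quantities.
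\end{proof}

\begin{proposition}\label{prop:newton}
There is an integer $C_0$, depending only on $\alpha$, with the following
property. Let $F$ be $M$-regular over $(I,h,r)$, let $0<\delta<\min(h,r)$, and
assume that $\|R\|_{h,r}\le(\delta/M)^{C_0}$. Then there is an exact
$2M$-regular family over $(I,h-\delta,r-\delta)$ at distance at most
$(M/\delta)^{C_0}\|R\|_{h,r}$ from $F$.
\end{proposition}

\begin{proof}
Apply lemma~\ref{lem:step} repeatedly, with the losses $2^{-n-1}\delta$,
$n\ge0$. Each time choose $w$ from (ii) so that (\ref{eq:solv}) holds. Let
$\rho_n$ be the norm of the $n$-th defect and $\Lambda=M/\delta\ge2$. If the
$n$-th family is $2M$-regular, then the next one has distance at most
$(2^{n+2}\Lambda)^C\rho_n$ from it, and
$\rho_{n+1}\le(2^{n+2}\Lambda)^C\rho_n^2$. With this $C$, the numbers
$q_n=(2^{n+3}\Lambda)^C\rho_n$ satisfy $q_{n+1}\le q_n^2$.

For large $C_0$ we have $2q_0\le M^{-C_1}$. By induction all families then stay
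within distance $\sum q_n\le2q_0$ of the corresponding restriction of $F$, so
they are $2M$-regular by lemma~\ref{lem:stable}. They converge over
$(I,h-\delta,r-\delta)$, and the limit has the stated properties.
\end{proof}

\section{Families near an edge}\label{sec:edges}

\subsection{The expansion at an edge}

In this subsection $v\in\cS_h(U)$, the energy $E_0\in U$ is an edge of
$\Sigma_v$, and $\eps,\kappa,B$ are as in (\ref{eq:red}). We will pass through
infinitely many edges, so we need $B$ on the full strip.

\begin{lemma}\label{lem:extend}
$B$ extends holomorphically to $|\im x|<h$.
\end{lemma}

\begin{proof}
Write $B=\sum B_je^{ijx}$, where $j$ runs through $\Z$ or through
$\Z+\frac12$. Put $\zeta_j=e^{ij\alpha}$ and
$Z=\left(\begin{smallmatrix}0&\kappa\\0&0\end{smallmatrix}\right)$. By
(\ref{eq:red}) we have $\eps^kA_k(x)=B(x+k\alpha)(\Id+kZ)B(x)^{-1}$. So for a
polynomial $P(\zeta)=\sum c_k\zeta^k$ and real $x$,
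\begin{equation}\label{eq:poly}
\sum_kc_k\eps^kA_k(x)=\sum_jB_je^{ijx}
\bigl(P(\zeta_j)\Id+\zeta_jP'(\zeta_j)Z\bigr)B(x)^{-1}.
\end{equation}
Fix an index $m$ and define
\[
Q_n(\zeta)=\prod_{0<|l|\le n}\frac{\zeta-\zeta_{m+l}}{\zeta_m-\zeta_{m+l}},
\qquad P_n(\zeta)=Q_n(\zeta)^2\bigl(1-2Q_n'(\zeta_m)(\zeta-\zeta_m)\bigr).
\]
Then $P_n(\zeta_m)=1$ and $P_n'(\zeta_m)=0$, and $P_n$, $P_n'$ vanish at
$\zeta_{m+l}$ for $0<|l|\le n$.

The function $\log|1-e^{i\theta}|$ has continuous majorants with arbitrarily
small mean. By equidistribution the numerator of $Q_n$ is therefore at most
$e^{o(n)}$ on the unit circle. The denominator has modulus
$\prod_{l=1}^n|1-e^{il\alpha}|^2$, which is $e^{o(n)}$ for Diophantine
$\alpha$ \cite{HL}. Hence the coefficients of $P_n$ are at most $e^{o(n)}$, and
so are $P_n$ and $P_n'$ on the unit circle.

Let $\Phi_n$ be the left side of (\ref{eq:poly}) for $P=P_n$. It is holomorphic
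in $|\im x|<h$. On the real axis it converges exponentially fast to
$B_me^{imx}B(x)^{-1}$, since the $B_j$ decay exponentially. On a line
$\im x=y$ with $|y|<h$ the Lyapunov exponent vanishes, so
$\|A_k\|\le e^{o(k)}$ uniformly on this line \cite{F}. Thus
$\|\Phi_n\|\le e^{o(n)}$ there. By the three lines theorem
$\Phi_{n+1}-\Phi_n$ is exponentially small on every closed substrip. So
$B_mB^{-1}$ extends for each $m$. The rows of all the $B_m$ span $\C^2$, because
$B$ is invertible. Hence $B^{-1}$ extends, and so does $B$, as $\det B=1$.
\end{proof}

Let $(u,p)$ be the first row of $B$. After multiplying $B$ from the right by a
constant diagonal matrix we may assume $[u^2]=1$. Put
$D_0f=\eps(f_++f_-)+(v-E_0)f$. By (\ref{eq:red}) the second row of $B$ is
$\eps(u_-,\,p_--\kappa u_-)$, and
\begin{equation}\label{eq:up}
D_0u=0,\qquad D_0p=-\eps\kappa(u_+-u_-),\qquad
\eps(up_--pu_--\kappa uu_-)=1 .
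\end{equation}

\begin{lemma}\label{lem:series}
There are formal series $\psi=u+\sum_{n\ge1}\psi_nz^n$ and
$E=\sum_{n\ge0}E_nz^n$ with $D\psi=0$. The $E_n$ are real, the $\psi_n$ are
holomorphic in $|\im x|<h$ and have the parity of $u$, and
\[
N=1+O(z),\qquad W=-\frac{2i}{\kappa}z+O(z^2).
\]
\end{lemma}

\begin{proof}
Let $f$ be holomorphic in the strip, with the parity of $u$ and with $[uf]=0$.
Solve
\[
b-b_-=-uf,\qquad a-a_-=pf+\kappa b_- .
\]
This is possible, since $\kappa\ne0$ allows us to choose $[b]$ so that the last
right hand side has mean zero. With (\ref{eq:up}) we find
\begin{align*}
D_0(au)&=\eps\bigl((upf)_++\kappa bu_+-pfu_--\kappa b_-u_-\bigr),\\
D_0(bp)&=\eps\bigl(-(upf)_++ufp_--\kappa b(u_+-u_-)\bigr),
\end{align*}
and the sum is $\eps f(up_--pu_--\kappa uu_-)=f$. So $D_0\varphi=f$ can be
solved in the strip.

The coefficient of $z^n$ in $D\psi=0$ reads $D_0\psi_n=E_nu+f_n$, where $f_n$
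is determined by the lower orders. We take $E_n=-[uf_n]$ and solve for
$\psi_n$. For $n=1$ we have $f_1=-i\eps(u_+-u_-)$, so $E_1=0$ and we can take
$\psi_1=ip/\kappa$. Then the last identity in (\ref{eq:up}) gives the expansion
of $W$. Finally
\[
NE=\eps e^{iz}[\psi^*\psi_+]+\eps e^{-iz}[\psi^*\psi_-]+[v\psi\psi^*].
\]
The right hand side and $N$ are invariant under $*$, so the $E_n$ are real.
\end{proof}

These series need not converge. Only their Taylor polynomials will be used.

\subsection{Adding an interval}\label{sub:add}

\begin{proposition}\label{prop:add}
Let $F=(v,\psi,E)$ be an exact regular family over $(I,h,r)$ with
$v\in\cS_h(U)$. Let $E_0\in U$ be an edge of $\Sigma_v$, and let $0<h'<h$ and
$\eta>0$. Then there are a nondegenerate interval $J$, disjoint from $I$, and an
exact regular family $(\tilde v,\tilde\psi,\tilde E)$ over some
$(I\cup J,h',r')$, such that
\[
\|\tilde v-v\|_{h'}<\eta,\qquad|\tilde E-E|<\eta\ \text{ on } I,\qquad
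|\tilde E-E_0|<\eta\ \text{ on } J .
\]
\end{proposition}

\begin{proof}
Fix $h_1\in(h',h)$. For small $t>0$ put $J=[2t,3t]$, and define a family $F_t$
over $(I\cup J,h_1,t)$ with potential $v$ as follows. Near $I$ it is the
restriction of $F$. Near $J$ it consists of the Taylor polynomials of degree
$2C_0$ of the series in lemma~\ref{lem:series}. As $t\to0$, its defect has norm
$O(t^{2C_0+1})$, and condition (i) holds with a constant $O(1/t)$.

We claim that (ii) holds with a constant independent of $t$. Let $S^0$ be the
set of all $j$ with $\dist(z_j,I)<t$, and let $S^1=\{j:t<z_j<4t\}$. Split
$K=(K^0,K^1)$ accordingly. For a sequence $\xi$ on $S^1$ set
\begin{equation}\label{eq:T}
T\xi=\sum_{j\in S^1}\bigl(\xi_je^{ijx}+\bar\xi_je^{-ijx}\bigr).
\end{equation}
The sets $S^1$, $-S^1$ and $\{0\}$ are disjoint, so
$\|T\xi\|_\sigma=2|\xi|_\sigma$. We show that, uniformly in $\sigma\le h_1$,
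\begin{equation}\label{eq:blocks}
|K^1T\xi-\xi|_\sigma\le o(1)\,|\xi|_\sigma,\qquad
|K^0T\xi|_\sigma\le O(t)\,|\xi|_\sigma .
\end{equation}

Near $J$ we have $\psi=u+O(t)$ in norm. Hence $K^1$ is bounded uniformly in $t$
and $\sigma$, and $K^1w$ differs by $O(t)\|w\|_\sigma$ from the sequence
$[(w-[wu^2])u^2]_j$, $j\in S^1$. If $n$ is the difference of two distinct
elements of $S^1\cup-S^1\cup\{0\}$, then $|e^{in\alpha}-1|\le16t$. So
$|n|\ge n_t=(c/16t)^{1/\tau}$ by (\ref{eq:dio}). Let $\omega$ be the part of the
Fourier series of $u^2$ with $|n|\ge n_t$. For $w=T\xi$ and $j\in S^1$ we obtain
\[
[wu^2]_j=\xi_j+[w\omega]_j,\qquad[wu^2]=[w\omega].
\]
Since $\|\omega\|_{h_1}\to0$, this proves the first estimate.

For the second one we use that $F$ is exact on the whole of its original domain
$\Omega_r$. Assume $10t<r$, and let $m\in S^0$ and $l\in\pm S^1$. The point
$z_m-z_l$ lies within $5t$ of $I$, so it equals $z_{m-l}$ and $m-l\in S_r$. By
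(\ref{eq:vanish}) the function $[\psi^2]_{m-l}$ vanishes at this point. As
$|z_l|<4t$, Cauchy's estimate gives
\[
\bigl|[\psi^2]_{m-l}(z_m)\bigr|\le\frac{8t}r\sup_{\Omega_r}
\bigl|[\psi^2]_{m-l}\bigr| .
\]
Again by (\ref{eq:vanish}), the term with $e_w$ does not contribute to
$(K^0w)_m$. So for $w=T\xi$ we have
$(K^0w)_m=\sum_l[w]_l\,[\psi^2]_{m-l}(z_m)$, and
\[
|K^0w|_\sigma\le\frac{8t}r\,\|\psi^2\|_{h,r}\,\|w\|_\sigma .
\]
This proves (\ref{eq:blocks}).

Now let $\xi=(\xi^0,\xi^1)$ be given. Since $F$ is regular, there is $w^0$ with
$K^0w^0=\xi^0$ and $\|w^0\|_\sigma\le O(1)|\xi^0|_\sigma$. Put
\[
w=w^0+T(\xi^1-K^1w^0).
\]
Then $\|w\|_\sigma\le O(1)|\xi|_\sigma$, and
$|Kw-\xi|_\sigma\le o(1)|\xi|_\sigma$ by (\ref{eq:blocks}). The claim follows
from remark~\ref{rem:half}.

Thus $F_t$ is $M$-regular with $M=O(1/t)$. With $\delta=t/2$, the norm of its
defect multiplied by $(M/\delta)^{C_0}$ is $O(t)$. For small $t$
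proposition~\ref{prop:newton} yields an exact regular family over
$(I\cup J,h_1-t/2,t/2)$ at distance $O(t)$ from $F_t$. Restrict it to the
width $h'$.
\end{proof}

\subsection{Opening a gap}\label{sub:open}

\begin{proposition}\label{prop:gap}
Let $F=(v,\psi,E)$ be an exact regular family over $(I,h,r)$. Let $I'$ be
obtained by shortening one of the intervals of $I$, and let
$z_j\in I\setminus I'$. For $0<h'<h$ and $\eta>0$ there are an exact regular
family $(\tilde v,\tilde\psi,\tilde E)$ over some $(I',h',r')$ and a real
number $\lambda\notin\Sigma_{\tilde v}$, such that
\[
\|\tilde v-v\|_{h'}<\eta,\qquad|\tilde E-E|<\eta\ \text{ on } I',\qquad
|\lambda-E(z_j)|<\eta .
\]
\end{proposition}

\begin{proof}
Choose $w\in\cP_h$ with $(Kw)_j=1$ and $(Kw)_m=0$ for all other $m\in S_r$.
Restrict $F$ to a neighborhood of $I'$ that does not contain $z_j$. For the
restricted family, $tw$ satisfies (\ref{eq:solv}) for every $t>0$. Fix a small
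$\delta$. Lemma~\ref{lem:step} gives a family with potential $v+tw$, at distance
$O(t)$ from $F$ and with defect $O(t^2)$. For small $t$,
lemma~\ref{lem:stable} and proposition~\ref{prop:newton} turn it into an exact
regular family over $(I',h',r')$. Its distance from $F$ is $O(t)$, and its
potential is
\[
v_t=v+tw+O(t^2)\quad\text{in } \cP_{h'} .
\]
It remains to show that $\lambda_t=E(z_j)+te_w(z_j)$ is not in $\Sigma_{v_t}$
for small $t>0$.

From now on all functions belong to the original family $F$ and are evaluated
at $z=z_j$ and real $x$. Put
\[
\chi=e^{-ijx/2}\psi,\qquad\eps'=\eps e^{iz_j+ij\alpha/2}\in\{\pm1\},\qquad
X=\begin{pmatrix}\chi&\bar\chi\\\eps'\chi_-&\eps'\bar\chi_-\end{pmatrix}.
\]
The equation $D\psi=0$ becomes $AX=\eps'X_+$, where $A$ is the transfer matrix
of $v$ at the energy $E(z_j)$. The determinant of $X$ is $W$, which is a nonzero
imaginary constant by (\ref{eq:W}). Let $A^t$ be the transfer matrix of $v_t$ at
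$\lambda_t$, and let $f=e_w-w$. Then
$A^t=A\left(\begin{smallmatrix}1&0\\-tf&1\end{smallmatrix}\right)+O(t^2)$, and
therefore
\[
\eps'X_+^{-1}A^tX=\Id+tP+O(t^2),\qquad
P=\frac fW\begin{pmatrix}|\chi|^2&\bar\chi^2\\-\chi^2&-|\chi|^2\end{pmatrix}.
\]
We have $[f|\chi|^2]=0$ by the definition of $e_w$, and
$[f\chi^2]=-(Kw)_j=-1$. So
$[P]=W^{-1}\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ has the
real eigenvalues $\pm1/|W|$.

Solve $Y_+-Y=P-[P]$. Conjugating with $\Id+tY$ and then with a constant matrix,
we arrive at
\[
\begin{pmatrix}1+t/|W|&0\\0&1-t/|W|\end{pmatrix}+O(t^2),
\]
uniformly in $x$. For small $t$ these matrices preserve the cone
$|\zeta_2|\le|\zeta_1|$ in $\C^2$, and on it they multiply $|\zeta_1|$ by at
least $1+t/(2|W|)$. By (B) we conclude that $\lambda_t\notin\Sigma_{v_t}$.
\end{proof}

\section{Cantorval spectrum}\label{sec:cantorval}

\subsection{The construction}

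\begin{definition}
A nonempty compact subset of $\R$ is a \emph{Cantorval} if each of its edges is
a limit of other edges and a limit of interior points.
\end{definition}

These are the $M$-Cantorvals of \cite{MO}. The boundary of a compact subset of
$\R$ is the closure of its set of edges. Hence a Cantorval is the closure of its
interior, and its boundary is a Cantor set. It has uncountably many components,
and none of them is isolated.

\begin{theorem}\label{thm:main}
Let $\alpha$ be Diophantine, $U\subset\R$ open, and $v_0\in\cS_h(U)$. For all
$0<h'<h$ and $\eta>0$ there is a potential $v\in\cS_{h'}(U)$ with
$\|v-v_0\|_{h'}<\eta$ such that $\Sigma_v\cap U$ is a Cantorval. For $U=\R$ the
whole spectrum of $H_v$ is a Cantorval.
\end{theorem}

\begin{proof}
Choose widths $h=h_0>h_1>\cdots$ with a limit $h_\infty>h'$. List the pairs
$(q,\pm)$, $q\in\mathbb Q$, in a sequence in which each of them occurs
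infinitely often. We construct exact regular families $F_n=(v_n,\psi^n,E^n)$
over $(I_n,h_n,r_n)$ with $v_n\in\cS_{h_n}(U)$ and $I_n\subset I_{n+1}$. We
begin with $v_0$ and $I_0=\emptyset$.

Suppose that the $n$-th pair is $(q,+)$; for $(q,-)$ exchange left and right.
Call the step \emph{active} if $q\notin\Sigma_{v_n}$ and if
\[
\theta_n=\min\bigl(\Sigma_{v_n}\cap(q,\infty)\bigr)
\]
exists and lies in $U$. In an inactive step we only restrict $F_n$ to the width
$h_{n+1}$.

In an active step we apply proposition~\ref{prop:add} at the edge $\theta_n$.
This gives a new interval $J$, on which the energy is strictly monotone and as
close to $\theta_n$ as we wish. Pick a resonant point $z_j$ in the interior of
$J$, and a nondegenerate compact interval $J_n\subset J$ on which the energy is
smaller than at $z_j$. Then apply proposition~\ref{prop:gap} with
$I'=I_{n+1}=I_n\cup J_n$. We use both propositions with widths larger than
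$h_{n+1}$ and restrict afterwards. If the tolerances are small, the new
potential lies in $\cS_{h_{n+1}}(U)$ by lemma~\ref{lem:open}. We obtain $F_{n+1}$
and a number $\lambda_n<\theta_n+2^{-n}$ such that $v=v_{n+1}$ and $E=E^{n+1}$
satisfy
\begin{equation}\label{eq:keep}
\lambda_n\notin\Sigma_v,\qquad q<E<\lambda_n\ \text{ on } J_n,\qquad
E\text{ is not constant on } J_n .
\end{equation}

The conditions (\ref{eq:keep}) are open with respect to uniform changes of $v$
and of $E|_{J_n}$. In every step the changes $\|v_{n+1}-v_n\|_{h_{n+1}}$ and
$\sup_{I_n}|E^{n+1}-E^n|$ can be made as small as we like. So we can choose them
successively such that
\begin{itemize}
\item $v_n$ converges in $\cP_{h_\infty}$ to a potential $v$, which is so close
to $v_0$ that $\|v-v_0\|_{h'}<\eta$ and $v\in\cS_{h'}(U)$;
\item $E^n$ converges uniformly on each $I_m$ to a continuous function $E$;
\item the limits $v$ and $E$ satisfy (\ref{eq:keep}) for every active step.
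\end{itemize}
By lemma~\ref{lem:exact} and the continuity of the spectrum,
$E(I_m)\subset\Sigma_v$ for all $m$. In particular each $E(J_n)$ is a
nondegenerate interval in $\Sigma_v$.

Now let $\theta$ be an edge of the compact set $\Sigma_v\cap U$, say the right
endpoint of a complementary interval. Since $U$ is open, there is a rational
$q<\theta$ with $[q,\theta)\cap\Sigma_v=\emptyset$. Consider the steps that
belong to $(q,+)$. Since $\Sigma_{v_n}\to\Sigma_v$, all but finitely many of
them are active, and along them $\theta_n\to\theta$. By (\ref{eq:keep}),
\[
\theta\le\min E(J_n)<\max E(J_n)<\lambda_n<\theta_n+2^{-n}.
\]
So $\theta$ is a limit of interior points. The largest point of $\Sigma_v$ below
$\lambda_n$ is an edge in $(\theta,\lambda_n)$, so $\theta$ is also a limit of
other edges. For large $n$ all these points lie in $U$. Left endpoints are
treated in the same way with $(q,-)$.
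\end{proof}

\subsection{Consequences}\label{sub:cons}

Theorem~\ref{thm:main} applies to the almost Mathieu operator with
$0<\lambda<1$. Its potential is a limit of potentials with Cantorval spectrum
in every strip of width less than $-\log\lambda$. Near the zero potential one of
the intervals can be made long.

\begin{corollary}
For all $h>0$ and $\eta\in(0,1)$ there is $v$ with $\|v\|_h<\eta$ such that
$\Sigma_v$ is a Cantorval that contains $[\eta,2-\eta]$.
\end{corollary}

\begin{proof}
Let $I_0=[\delta,\pi/2-\delta]$ with a small $\delta$, and take $v_0=0$,
$\psi=1$, $E=2\cos z$ and $\eps=1$. This family is exact. We have $N=1$,
$W=2i\sin z$ and $(Kw)_j=[w]_j$. Since $S_r$ and $-S_r$ are disjoint, formula
(\ref{eq:T}) with $S_r$ in place of $S^1$ gives a right inverse of $K$. So the
family is regular. Start the proof of theorem~\ref{thm:main} from it, with the
width $2h$. On $I_0$ the limit $E$ is continuous and as close to $2\cos z$ as we
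like, so $\Sigma_v\supset E(I_0)\supset[\eta,2-\eta]$.
\end{proof}

Give the space $C^\omega=\bigcup_{h>0}\cP_h$ of all real analytic potentials its
inductive limit topology. A set is open if its intersection with each $\cP_h$ is
open.

\begin{corollary}\label{cor:dense}
a) The potentials whose spectrum is entirely subcritical form a nonempty open
subset of $C^\omega$. Those with Cantorval spectrum are dense in it.

b) For a dense set of $v\in C^\omega$ there are no critical energies, and the
subcritical part of $\Sigma_v$ is either empty or a Cantorval.
\end{corollary}

\begin{proof}
a) By lemma~\ref{lem:open}\,a) and compactness, the set in question is
$\bigcup_h\cS_h(\R)$. It is open by lemma~\ref{lem:open}\,b), and
theorem~\ref{thm:main} gives the density.

b) The potentials without critical energies are dense \cite{A1}. Let $v_0$ be
one of them. The subcritical and the supercritical part of its spectrum are
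relatively open, by lemma~\ref{lem:open}\,a) and by (A). Hence both are compact.
If the subcritical part is not empty, choose an open set $U$ that contains it
and whose closure misses the supercritical part. Then $v_0\in\cS_h(U)$ for some
$h>0$, and theorem~\ref{thm:main} applies. The spectrum outside $U$ stays
supercritical by (A).
\end{proof}

An energy is of \emph{Type~I} if the first positive slope of
$y\mapsto L(v,E,y)$ exists and equals $1$. Ge, Jitomirskaya and You conjectured
that, for an open and dense set of analytic potentials, the Type~I energies are
dense in the spectrum; see \cite[Conjecture~1(1)]{GJY1} and the introduction of
\cite{LYZ}.

\begin{corollary}
Let $\alpha$ be Diophantine. There is a nonempty open subset of $C^\omega$ in
which the potentials without any Type~I energy in the spectrum are dense. In
particular the conjecture is false in the topology of $C^\omega$.
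\end{corollary}

\begin{proof}
By corollary~\ref{cor:dense}\,a) it is enough to show that a subcritical
Cantorval spectrum contains no energy of Type~I. Being of Type~I means that $L$
has slope $1$ on some interval of values $y>0$. By (A) this condition is open in
$E$. The interior of $\Sigma_v$ is dense in $\Sigma_v$, so a single Type~I energy
would give an open interval of such energies inside $\Sigma_v$. On this interval
the integrated density of states is continuous and strictly increasing. Hence it
takes a value in $\frac{\alpha}{2\pi}\Z+\Z$ there. But a subcritical Type~I
energy with such a value is an endpoint of an open gap \cite{G}, which is a
contradiction.
\end{proof}

\begin{remark}
In \cite{LYZ} the conjecture is stated in the Banach space that belongs to one
fixed strip. Theorem~\ref{thm:main} loses an arbitrarily small part of the
strip, so we do not decide that version.
\end{remark}

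\section{Conclusion}

For a nonconstant analytic potential the supercritical spectrum is always nowhere
dense \cite{GJY2}, and the subcritical spectrum is nowhere dense generically
\cite{LYZ}. We have seen that the second statement can fail around every
subcritical energy at once, and that at Diophantine frequencies this happens for
a dense set of potentials.

The Diophantine condition entered the normal form (\ref{eq:red}), its extension
to the strip, and the estimate (\ref{eq:coh}). We do not know whether Cantorval
spectrum occurs at every irrational frequency.

It would also be good to know how large the interior can be. Our families live
over $(0,\pi/2)$, which for the free operator accounts for half of the states.
Whether the boundary of the spectrum of a nonconstant subcritical potential can
have measure zero, or can even be countable, is left open.

\begin{thebibliography}{GJY2}
\bibitem[AA]{AA} F.~Argentieri and A.~Avila, announced result (2026), reported
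in the introductions of \cite{GJY2} and \cite{LYZ}.
\bibitem[A1]{A1} A.~Avila, Global theory of one-frequency Schr\"odinger
operators, \emph{Acta Math.} 215 (2015), 1--54.
\bibitem[A2]{A2} A.~Avila, KAM, Lyapunov exponents and the spectral dichotomy
for typical one-frequency Schr\"odinger operators, arXiv:2308.11071.
\bibitem[AJ]{AJ} A.~Avila and S.~Jitomirskaya, The Ten Martini Problem,
\emph{Ann. of Math.} 170 (2009), 303--342.
\bibitem[BGM]{BGM} M.~Baake, A.~Gorodetski and J.~Maz\'a\v{c}, A naturally
appearing family of Cantorvals, arXiv:2401.05372.
\bibitem[BJ]{BJ} J.~Bourgain and S.~Jitomirskaya, Continuity of the Lyapunov
exponent for quasiperiodic operators with analytic potential,
\emph{J. Stat. Phys.} 108 (2002), 1203--1218.
\bibitem[DEG]{DEG} D.~Damanik, M.~Embree and A.~Gorodetski, Spectral properties
of Schr\"odinger operators arising in the study of quasicrystals,
arXiv:1210.5753.
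\bibitem[E]{E} L.~H.~Eliasson, Floquet solutions for the 1-dimensional
quasi-periodic Schr\"odinger equation, \emph{Comm. Math. Phys.} 146 (1992),
447--482.
\bibitem[F]{F} A.~Furman, On the multiplicative ergodic theorem for uniquely
ergodic systems, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 33 (1997),
797--815.
\bibitem[G]{G} L.~Ge, The Dry Ten Martini Problem for subcritical Type I
operators, arXiv:2609.37438.
\bibitem[GJY1]{GJY1} L.~Ge, S.~Jitomirskaya and J.~You, The Robust Ten Martini
Problem, arXiv:2609.15812.
\bibitem[GJY2]{GJY2} L.~Ge, S.~Jitomirskaya and J.~You, The Supercritical Ten
Martini Problem, arXiv:2611.13068.
\bibitem[GS]{GS} M.~Goldstein and W.~Schlag, On resonances and the formation of
gaps in the spectrum of quasi-periodic Schr\"odinger equations,
\emph{Ann. of Math.} 173 (2011), 337--475.
\bibitem[HSY]{HSY} R.~Han, W.~Schlag and F.~Yang, Cantor spectrum at a fixed
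Diophantine frequency, arXiv:2611.31904.
\bibitem[HL]{HL} G.~H.~Hardy and J.~E.~Littlewood, Notes on the theory of series
(XXIV): a curious power-series, \emph{Proc. Cambridge Philos. Soc.} 42 (1946),
85--90.
\bibitem[HK]{HK} T.~Hoffmann and N.~Kutz, Discrete curves in $\C P^1$ and the
Toda lattice, arXiv:math/0208190.
\bibitem[JKS]{JKS} S.~Jitomirskaya, D.~Koslover and M.~Schulteis, Continuity of
the Lyapunov exponent for analytic quasiperiodic cocycles,
\emph{Ergodic Theory Dynam. Systems} 29 (2009), 1881--1905.
\bibitem[J]{J} R.~Johnson, Exponential dichotomy, rotation number, and linear
differential operators with bounded coefficients,
\emph{J. Differential Equations} 61 (1986), 54--78.
\bibitem[LYZ]{LYZ} X.~Li, J.~You and Q.~Zhou, Cantor spectrum for typical
analytic one-frequency Schr\"odinger operators, arXiv:2612.44493.
\bibitem[MO]{MO} P.~Mendes and F.~Oliveira, On the topological structure of the
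arithmetic sum of two Cantor sets, \emph{Nonlinearity} 7 (1994), 329--343.
\bibitem[M]{M} J.~Moser, Convergent series expansions for quasi-periodic
motions, \emph{Math. Ann.} 169 (1967), 136--176.
\bibitem[MP]{MP} J.~Moser and J.~P\"oschel, An extension of a result by Dinaburg
and Sinai on quasi-periodic potentials, \emph{Comment. Math. Helv.} 59 (1984),
39--85.
\bibitem[P]{P} J.~P\"oschel, Examples of discrete Schr\"odinger operators with
pure point spectrum, \emph{Comm. Math. Phys.} 88 (1983), 447--463.
\bibitem[SY]{SY} M.~Sodin and P.~Yuditskii, Almost periodic Jacobi matrices with
homogeneous spectrum, infinite-dimensional Jacobi inversion, and Hardy spaces of
character-automorphic functions, \emph{J. Geom. Anal.} 7 (1997), 387--435.
\bibitem[Z]{Z} E.~Zehnder, Generalized implicit function theorems with
applications to some small divisor problems I,
\emph{Comm. Pure Appl. Math.} 28 (1975), 91--140.
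\end{thebibliography}

\end{document}
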